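\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Index shifts for mixed Steklov problems]{Large index shifts in eigenvalue inequalities for mixed Steklov problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compare the sloshing eigenvalues $\mu_n$ and the Steklov--Dirichlet eigenvalues $\lambda_n$ of a container in $\R^d$ satisfying the weak John condition. Ba\~nuelos, Kulczycki, Polterovich and Siudeja proved that $\mu_{n+1}\le\lambda_n$. We show that $\mu_{n+d-1}<\lambda_n$ if $d=2$ or $d\ge70$. The index can always be shifted by $c(e/2)^d$, and for a given container by a quantity of order $n^{1-1/(d-1)}$, which is optimal. For the Laplacian on Lipschitz domains, this removes convexity from the Levine--Weinberger inequality in dimensions at least $69$. It also confirms conjectures of Filonov and of Safarov and Filonov, and a conjecture of Freitas and Gama on convex domains.
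\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Mixed Steklov problems}
Let $d\ge2$. Throughout the paper $m=d-1$, and $(x,y)$ denotes a point of the half-space $\cH=\R^m\times(-\infty,0)$. A \emph{container} is a bounded Lipschitz domain $W\subset\cH$ whose boundary includes a free surface $F=F'\times\{0\}$, where $F'\subset\R^m$ is a bounded Lipschitz domain. Put $B=\partial W\setminus F$. The sloshing problem and the Steklov--Dirichlet problem are
\[
\begin{cases}\Delta v=0&\text{in }W,\\ \partial_yv=\mu v&\text{on }F,\\ \partial_\nu v=0&\text{on }B,\end{cases}
\qquad\qquad
\begin{cases}\Delta u=0&\text{in }W,\\ \partial_yu=\lambda u&\text{on }F,\\ u=0&\text{on }B.\end{cases}
\]
Their eigenvalues $0=\mu_1<\mu_2\le\dots$ and $0<\lambda_1\le\lambda_2\le\dots$ are the min-max values of $\int_W|\nabla v|^2/\int_F|v|^2$ on $H^1(W)$ and on $H_0=\{u\in H^1(W):u|_B=0\}$, respectively.

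The \emph{standard John condition} is the inclusion $W\subset F'\times(-\infty,0)$. It implies the \emph{weak John condition}
\begin{equation}\label{john}
\int_We^{ay}\,dx\,dy\le |F'|/a\qquad\text{for all }a>0.
\end{equation}

\subsection{Main results}
Ba\~nuelos, Kulczycki, Polterovich and Siudeja \cite{BKPS} proved that \eqref{john} implies $\mu_{n+1}<\lambda_n$ for $d\ge3$, and $\mu_{n+1}\le\lambda_n$ for $d=2$. They obtained $\mu_{n+d-1}<\lambda_n$ when the standard John condition holds and $F'$ is convex. Our first theorem dispenses with these two extra assumptions in all but finitely many dimensions.

\begin{theorem}\label{main1}
Let $W\subset\R^d$ satisfy the weak John condition. If $d=2$ or $d\ge70$, then
\begin{equation}\label{full}
\mu_{n+d-1}<\lambda_n\qquad\text{for all }n\ge1.
\end{equation}
\end{theorem}

For $d=2$ this is the strict inequality left open in \cite[section 4.2]{BKPS}. In high dimensions the shift $d-1$ is far from the truth. Define
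\[
P_n=\max\{p:\ \mu_{n+p}<\lambda_n\}.
\]

\begin{theorem}\label{main2}
There is an absolute constant $c>0$ such that, for every $W\subset\R^d$ satisfying the weak John condition and every $n\ge1$,
\[
P_n\ge c\,(e/2)^d.
\]
If $d\ge9$, then also $P_n\ge n^{1-7/m}/(600\,d^4)$.
\end{theorem}

The next result gives the optimal growth in $n$ in every dimension, including the physical one. Optimality is shown in section \ref{box}.

\begin{theorem}\label{main3}
Let $d\ge3$.

\noindent{\rm(i)} If $W$ satisfies the weak John condition, there is $c_W>0$ such that
\[
P_n\ge c_W\,n^{1-1/m}\qquad\text{for all }n\ge1.
\]
{\rm(ii)} If $W$ satisfies the standard John condition and $F'$ is convex, one can take $c_W=c_d\,|\partial F'|\,|F'|^{1/m-1}$, where $c_d>0$ depends only on $d$.
\end{theorem}

These theorems are new for cylinders as well, where they become statements about the Laplacian.

\begin{cor}\label{laplace}
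Let $\tilde\mu_n$ and $\tilde\lambda_n$, $n\ge1$, be the Neumann and Dirichlet eigenvalues of a bounded Lipschitz domain $\Omega\subset\R^m$, $m\ge2$. Then $\tilde\mu_{n+p}\le\tilde\lambda_n$ for all $n$ in each of the following cases:
\begin{enumerate}
\item[(a)] $p=m$ and $m\ge69$;
\item[(b)] $p=\lceil c\,(e/2)^m\rceil$, with an absolute constant $c>0$;
\item[(c)] $p=\lceil c_\Omega\,n^{1-1/m}\rceil$, with some $c_\Omega>0$;
\item[(d)] $\Omega$ is convex and $p=\lceil c_m|\partial\Omega|\,(n/|\Omega|)^{1-1/m}\rceil$, with some $c_m>0$.
\end{enumerate}
\end{cor}

\subsection{Discussion}
We know of no earlier improvement of the shift in \cite{BKPS} under the weak John condition, so we compare with results on the Laplacian. Levine and Weinberger \cite{LW} proved $\tilde\mu_{n+m}\le\tilde\lambda_n$ for convex domains. This is conjectured for all domains \cite[Conjecture 3.2.42]{LMP}, but the best bound known for all domains and all $n$ has been $\tilde\mu_{n+1}<\tilde\lambda_n$, due to Friedlander \cite{Fri} and Filonov \cite{F1}. Rohleder \cite{R1,R2} settled the case of simply connected planar domains. The inequality $\tilde\mu_3<\tilde\lambda_1$ was proved by Tang and Zhang \cite{TZ} for $m=2$ and by Filonov \cite{F3} for $m\ge3$. Part (a) of Corollary \ref{laplace} proves the conjecture for $m\ge69$.

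Filonov \cite{F2} established (b) for $n=1$, and for all $n$ on convex domains. Part (b) proves his Conjecture 1.5 for Lipschitz domains. Safarov and Filonov \cite{SF} obtained the analogue of (c) with exponent $1-3/m$, and the exponent $1-1/m$ corresponds to their conjecture; see \cite[section 2]{FG}. Freitas and Gama \cite{FG} reached that exponent, with an explicit constant and for large $n$, under a non-periodicity assumption on billiards; see \cite{Iv} for recent progress in the plane. Part (d) proves Conjecture 2 of \cite{FG}, and the inequality of their Conjecture 1 for convex domains. For $n=1$ it is due to Hatcher \cite{Ha}.

We do not obtain \eqref{full} in its entirety for $3\le d\le69$. In this range our theorems give it for $n\ge n_0$, with $n_0$ independent of $W$ if $d\ge9$. We also do not know whether $c_W$ in Theorem \ref{main3}(i) can be chosen to depend only on $d$.

As in \cite{Fri,F1,BKPS}, we look for exact solutions of negative energy among superpositions of plane waves. Treating their energy as an integral operator on the sphere is an idea of \cite{SF,Sa}. Condition \eqref{john} says that this operator has nonpositive trace. For Theorem \ref{main3} we show that its trace norm is large and cannot come from a few negative eigenvalues. For Theorem \ref{main2} we first deform the plane waves by a single layer potential, which makes the trace negative by a definite amount.

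\subsection{Plan of the paper}
Section 2 treats cylinders and derives Corollary \ref{laplace}. Sections 3.1--3.4 contain the estimates for plane waves. The theorems are proved in sections 4.1--4.3.

\section{Examples}
\subsection{Cylindrical domains}
For $W=\Omega\times(-l,0)$ and $F'=\Omega$, separation of variables gives \cite[section 2.1]{BKPS}
\[
\mu_n=\sqrt{\tilde\mu_n}\tanh\big(l\sqrt{\tilde\mu_n}\big),\qquad
\lambda_n=\sqrt{\tilde\lambda_n}\coth\big(l\sqrt{\tilde\lambda_n}\big).
\]
The proof of Theorem \ref{main3}(i) shows that $c_W$ depends only on $F'$ and on the constant $c_0$ in \eqref{cone} below. It is therefore uniform in $l\ge1$. Letting $l\to\infty$ in the three theorems, we obtain Corollary \ref{laplace}.

\subsection{Rectangular containers}\label{box}
Take $\Omega=(0,\pi)^m$ and $l=1$. The sloshing eigenvalues are $|j|\tanh|j|$ with $j\in\mathbb Z_{\ge0}^m$, and the Steklov--Dirichlet eigenvalues are $|j|\coth|j|$ with $j\in\mathbb Z_{>0}^m$. Both equal $|j|+O(1)$. The two counting functions at level $k$ thus have the same leading term, of order $k^m$, and remainders $O(k^{m-1})$. Hence $P_n=O(n^{1-1/m})$, and the exponent in Theorem \ref{main3} is optimal. For $d=2$ one finds $P_n=1$, so Theorem \ref{main1} is sharp in that dimension.

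\section{Plane waves and solutions of negative energy}
In this section $W$ satisfies \eqref{john}. This condition is invariant under dilations, and replacing $W$ by $kW$ divides all eigenvalues by $k$. We may therefore work at the spectral level $1$. Put
\[
N_N=\#\{j:\mu_j<1\},\qquad N_D=\#\{j:\lambda_j\le1\},\qquad p=N_N-N_D.
\]
If $\lambda_n=1$, then $N_D\ge n$ and $P_n\ge p$.

\subsection{The energy form}
We start with a geometric remark. Nearby points of $\partial W$ are joined in $\partial W$ by a path of length comparable to their distance. By invariance of domain $F$ is open in $\partial W$, so a path from $F$ to $B$ meets $\partial F'\times\{0\}$. Hence there is $c_0>0$, unchanged by dilations, such that
\begin{equation}\label{cone}
\{z\in\cH:\ |z-(x,0)|<c_0\dist(x,\partial F')\}\subset W\qquad(x\in F').
\end{equation}

Functions are complex valued. On $H^1(W)$ we use
\[
q(u,v)=\int_W\nabla u\cdot\nabla\bar v-\int_Fu\bar v,\qquad
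\|v\|_*^2=\int_W|\nabla v|^2+\int_F|v|^2,
\]
and write $q(v)=q(v,v)$. Then $q(u,v)=\langle Ju,v\rangle_*$, where $J$ is self-adjoint, $\|J\|\le1$ and $I-J$ is compact. The closed subspace
\[
\cS=\{v\in H^1(W):\ q(v,u)=0\text{ for all }u\in H_0\}
\]
consists of harmonic functions with $\partial_yv=v$ on $F$. Elements of $H_0$ are extended by zero to $\cH$. The extensions lie in $H^1(\cH)$, and their traces vanish outside $F$. The following lemma is the argument of \cite{F1,BKPS}.

\begin{lemma}\label{index}
If $q$ is negative definite on a subspace $Y\subset\cS$, then $\dim Y\le p$. In particular, $p\ge0$.
\end{lemma}
\begin{proof}
Let $U$ be spanned by the Steklov--Dirichlet eigenfunctions with $\lambda_j\le1$, and let $Z=\ker J$. The spaces $U,Z,Y$ are mutually $q$-orthogonal, so $q\le0$ on their sum. The sum is direct. Indeed, if $u+z+v=0$, then $q(v)=0$, so $v=0$ and $u\in H_0\cap Z$. The extension of $u$ is then weakly harmonic in $\cH$ and has bounded support, so $u=0$. The min-max principle gives $N_D+\dim Z+\dim Y\le N_N+\dim Z$.
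\end{proof}

In the rest of section 3, $m\ge2$. Let $\chi$ be the indicator function of $F'$, let $b_m$ be the volume of the unit ball of $\R^m$, and put
\[
\rho(x)=2\int_{\{y:\,(x,y)\in W\}}e^{2y}\,dy,\qquad V=(2\pi)^{-m}b_m|F'|.
\]
Then $0\le\rho\le1$, and $\int\rho\le|F'|$ by \eqref{john}. We denote by $d\omega$ the surface measure on $S^{m-1}$ multiplied by $(2\pi)^{-m}$; its total mass is $mV/|F'|$. Define
\[
Ef(x)=\int f(\omega)e^{i\omega\cdot x}d\omega,\qquad L\varphi=e^y\varphi(x)\big|_W,\qquad e_\omega=e^{y+i\omega\cdot x}.
\]
By Green's formula, $e_\omega$ and $LEf$ belong to $\cS$.

\begin{lemma}\label{trace}
Let $R$ be a bounded operator on $\cS$. The self-adjoint operator $K_R$ on $L^2(S^{m-1})$ with quadratic form $q(RLEf)$ is of trace class, has trace $\int q(Re_\omega)\,d\omega$, and has at most $p$ negative eigenvalues.
\end{lemma}
\begin{proof}
We have $K_R=(RLE)^*J(RLE)$, and $RLE$ is a Hilbert--Schmidt operator with vector-valued kernel $Re_\omega$. This gives the first two claims. The third follows from Lemma \ref{index}.
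\end{proof}

Write $K=K_I$ and $\hat\varphi(\xi)=\int\varphi e^{-i\xi\cdot x}dx$. Integration in $y$ gives
\begin{gather}
\langle Kf,f\rangle=\int\frac\rho2\big(|\nabla Ef|^2+|Ef|^2\big)-\chi|Ef|^2\,dx,\label{Kform}\\
q(e_\omega,e_{\omega'})=-\hat g(\omega'-\omega),\qquad g=\chi-\rho-\tfrac14\Delta\rho.\label{Kkernel}
\end{gather}
Since $q(e_\omega)=\int\rho-|F'|\le0$, we have $\tr K\le0$. Thus the trace norm of $K$ is controlled by its negative part $K_-\ge0$:
\begin{equation}\label{negpart}
\|K\|_1\le2\tr K_-.
\end{equation}

\subsection{Volume estimates}
Let $j$ be the first positive zero of the Bessel function $J_{m/2-1}$, and put
\[
\eta=\frac1{(2\pi)^m|F'|}\int_{|\xi|\le2+4/m}|\hat\chi|^2\,d\xi\le1.
\]
Part (a) below follows Kr\"oger \cite{Kr}; see \cite{HL} for bounds of this type for the sloshing problem. Kr\"oger's bound was combined with the Faber--Krahn inequality in high dimensions in \cite{F2}.

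\begin{lemma}\label{volume}
{\rm(a)} $N_N\ge V/d$.

\noindent{\rm(b)} If $N_D\ge1$, then $V\ge e^{-1}(j/2)^m\,\Gamma(m/2+1)^{-2}$.

\noindent{\rm(c)} $N_D\le\frac12e^2\eta V\le4V$.
\end{lemma}
\begin{proof}
(a) Let $\Pi$ be the orthogonal projection in $L^2(F')$ onto the traces of the first $N_N$ sloshing eigenfunctions. Eigenfunction expansion gives $q(v)\ge-\|\Pi v\|^2$ on $H^1(W)$. For $v=e^{i\xi\cdot x+|\xi|y}$, condition \eqref{john} yields $(1-|\xi|)|F'|\le\|\Pi e^{i\xi\cdot x}\|^2$. Integrate over $|\xi|<1$ and use Plancherel's theorem.

(b) Let $r$ be the radius of a ball of volume $|F'|$, and let $\alpha(y)|F'|$ be the volume of the section of $W$ at height $y$. Taking $a=1/h$ in \eqref{john}, we get $\int_{-h}^0\alpha\le eh$. By Jensen's inequality,
\[
\int_{-h}^0\alpha^{-2/m}dy\ge e^{-2/m}h\qquad(h>0).
\]
Let $u$ be the first Steklov--Dirichlet eigenfunction. Put $f(y)=\|u(\cdot,y)\|_{L^2}$ and $f_*(y)=\min_{[y,0]}f$. The superlevel sets of $f_*$ are intervals ending at $0$, so $\int\alpha^{-2/m}f_*^2\ge e^{-2/m}\int f_*^2$. Also $|f_*'|\le|f'|\le\|\partial_yu(\cdot,y)\|_{L^2}$. With $\kappa=e^{-1/m}j/r$, the Faber--Krahn inequality in each section gives
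\[
\lambda_1f(0)^2=\int_W|\nabla u|^2\ge\int_{-\infty}^0\big(f_*'^2+\kappa^2f_*^2\big)dy\ge\kappa f(0)^2.
\]
Hence $\kappa\le1$. It remains to note that $V=(r/2)^m\Gamma(m/2+1)^{-2}$.

(c) The traces $\varphi$ of the functions $u\in U$ form an $N_D$-dimensional subspace of $L^2(F')$. Harmonic extension to $\cH$ minimizes energy, so $\langle\sqrt{-\Delta}\,\varphi,\varphi\rangle\le\int|\nabla u|^2\le\|\varphi\|^2$. Let $a=1+2/m$ and $h(\xi)=(a-|\xi|)_+$. Then $\chi h(-i\nabla)\chi$ has at least $N_D$ eigenvalues that are at least $2/m$. Computing its Hilbert--Schmidt norm, we find
\[
\frac{4N_D}{m^2}\le(2\pi)^{-2m}\int|\hat\chi|^2\,(h*h)\,d\xi .
\]
The function $h*h$ vanishes for $|\xi|>2a$ and is at most $\|h\|_2^2=2b_ma^{m+2}/((m+1)(m+2))$. Therefore $N_D\le\frac{m+2}{2(m+1)}a^m\eta V$. The claim follows from $m\log a\le2-\frac2{m+2}$.
\end{proof}

\subsection{A single layer deformation}
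Assume here that $m\ge8$, and fix $\theta>0$. Let $w(t)=w(0)(1-t^2)_+^{(m-3)/2}$ be the probability density of one coordinate of a uniformly distributed point of $S^{m-1}$. Put
\begin{gather*}
\phi(s)=\mathrm{p.v.}\!\int\frac{w(t)\,dt}{s-t}+\pi\theta w(s),\qquad\Phi(s)=s\phi(s),\\
T=\int_0^\infty\min\{1,\,3|F'|(4\pi t)^{-m/2}\}\,dt=\frac m{m-2}\,\frac{(3|F'|)^{2/m}}{4\pi},
\end{gather*}
and $M=5+4T\sqrt{1+\theta^2}$. With $s=|\xi|/2$ we have $\hat g=\hat\chi-(1-s^2)\hat\rho$. Define
\begin{equation}\label{Q}
\begin{aligned}
Q(\xi)&=\frac{s^2}2|\hat\rho|^2-\operatorname{Re}\big(\hat\rho\,\overline{\hat g}\big)+\frac{\Phi(s)}{2s^2}|\hat g|^2\\
&=\frac{|\hat\chi-\hat\rho|^2+(\Phi(s)-1)|\hat g|^2}{2s^2}.
\end{aligned}
\end{equation}

\begin{prop}\label{layer}
We have
\[
p\ge\frac{\pi mV}{4MT}\cdot\frac1{(2\pi)^m|F'|}\int_{\R^m}Q(\xi)\,d\xi .
\]
\end{prop}
\begin{proof}
We construct an operator $A=A_1+A_2$ on $H^1(W)$. For $v\in\cS$, the function $Av$ is a single layer potential on $B$ with density $\partial_\nu v$. The term $A_2$ is its component with vertical profile $e^y$.

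\emph{Step 1. The operator $A_1$.} Let $q_\cH$ be the form $q$ with $W,F'$ replaced by $\cH,\R^m$. For $u\in H^1(\cH)$ put $u^0=2\int_{-\infty}^0ue^ydy$ and $u^\perp=u-e^yu^0$. Integration by parts in $y$ gives
\begin{equation}\label{split}
q_\cH(e^y\varphi,u)=\tfrac12\langle H\varphi,u^0\rangle,\qquad H=-\Delta_x-1,\quad\varphi\in H^1(\R^m).
\end{equation}
Let $X_0=\{u\in H^1(\cH):u^0=0\}$; it contains every $u^\perp$. For $u\in X_0$ we have $u(x,0)=\int e^y\partial_yu\,dy$, whence $|u(x,0)|^2\le\frac12\int|\partial_yu|^2dy$. Consequently
\[
\|u|_W\|_*^2\le\tfrac32\int_\cH|\nabla u|^2\le3q_\cH(u).
\]
Let $X$ be the completion of $X_0$ with respect to $q_\cH$. Restriction to $W$ extends to an operator $\iota:X\to H^1(W)$ of norm at most $\sqrt3$. Set $A_1=\iota\iota^*J$. Then $\|A_1\|\le3$ and $q(A_1v,v)\ge0$.

For $z\in X_0$ and $u\in H_0$, \eqref{split} shows that $q(\iota z,u)=q_\cH(z,u)=\langle z,u^\perp\rangle_X$. By density the outer equality holds for $z\in X$. Taking $z=\iota^*Jv$, we get
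\begin{equation}\label{A1}
q(A_1v,u)=q(v,u^\perp|_W)\qquad(v\in H^1(W),\ u\in H_0).
\end{equation}

\emph{Step 2. The operator $A_2$.} Regard $L$ as a map from $H^1(\R^m)$ to $H^1(W)$, so that $L^*$ takes values in $H^{-1}(\R^m)$. For $\eps>0$ and $r\ge-1$ put
\[
\gamma_\eps(r)=\frac{1-e^{-r/4}}r+e^{-r/4}\int_0^\infty e^{-\eps t}(\sin tr+\theta\cos tr)\,dt.
\]
The integral equals $(r+\theta\eps)/(r^2+\eps^2)$. As $\eps\to0$, therefore, $\gamma_\eps\to\mathrm{p.v.}\frac1r+\pi\theta\delta_0$, and $r\gamma_\eps(r)\to1$ boundedly for $r\ne0$.

We have
\begin{equation}\label{Lnorm}
\|L\varphi\|_*^2=\int\frac\rho2\big(|\nabla\varphi|^2+|\varphi|^2\big)+\chi|\varphi|^2\le\tfrac12\langle(H+4)\varphi,\varphi\rangle .
\end{equation}
Hence $\|L\psi(H)L^*\|\le\sup_{r\ge-1}\frac12(r+4)|\psi(r)|$. This is at most $1$ for $\psi=(1-e^{-r/4})/r$, and at most $2$ for $\psi=e^{-zr}$ with $z=\frac14+it$.

For large $|t|$ we use dispersion, as in Kato \cite{Ka}. The kernel of $e^{-zH}$ is $e^z(4\pi z)^{-m/2}e^{-|x|^2/(4z)}$. Let $\mathcal D=(1,\nabla)$ and $\zeta=|x|/(2|z|)$. The matrix kernel of $\mathcal De^{-zH}\mathcal D^*$ has norm at most
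\[
e^{1/4}(4\pi|t|)^{-m/2}\Big(1+\zeta^2+\frac1{2|z|}\Big)e^{-\zeta^2/4}\le4(4\pi|t|)^{-m/2}.
\]
By \eqref{Lnorm}, $L$ is the composition of $(\chi+\rho/2)^{1/2}\mathcal D$ with a contraction, and $\int(\chi+\rho/2)\le\frac32|F'|$. Altogether,
\[
\|Le^{-zH}L^*\|\le2\min\{1,\,3|F'|(4\pi|t|)^{-m/2}\}.
\]
It follows that $A_2=\lim_{\eps\to0}2L\gamma_\eps(H)L^*J$ exists in norm, and that $\|A_2\|\le2+4T\sqrt{1+\theta^2}$. For $u\in H_0$, \eqref{split} gives
\[
q(A_2v,u)=\lim_{\eps\to0}\langle H\gamma_\eps(H)L^*Jv,u^0\rangle=q(v,Lu^0).
\]
Adding \eqref{A1}, we obtain $q(Av,u)=q(v,u)$ for all $u\in H_0$. Since $JA$ is self-adjoint, we have shown that
\begin{equation}\label{A}
A\cS\subset\cS,\qquad q(Av,v')=q(v,Av'),\qquad\|A\|\le M.
\end{equation}

\emph{Step 3. The trace.} The Fourier transform of $L^*Je_\omega$ at the point $\omega+\xi$ is
\[
q\big(e_\omega,Le^{i(\omega+\xi)\cdot x}\big)=\Big(1+\frac{\omega\cdot\xi}2\Big)\hat\rho(\xi)-\hat\chi(\xi)=\frac r4\hat\rho(\xi)-\hat g(\xi),
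\]
where $r=|\omega+\xi|^2-1$. Thus
\[
q(A_2e_\omega,e_\omega)=\lim_{\eps\to0}\frac2{(2\pi)^m}\int\gamma_\eps(r)\Big|\frac r4\hat\rho-\hat g\Big|^2d\xi,
\]
uniformly in $\omega$. Average over $\omega$. For fixed $\xi$ we have $r=4s(s-t)$, where $t$ has density $w$. The averages of $r^2\gamma_\eps$, $r\gamma_\eps$ and $\gamma_\eps$ therefore tend to $4s^2$, $1$ and $\phi(s)/(4s)$. Dominated convergence applies. For $|\xi|\le3$ these averages are $O(1/s)$ uniformly in $\eps$, because $w$ is Lipschitz, and for $|\xi|>3$ the integrand is $O(|\hat\rho|^2+|\hat\chi|^2)$. As $q(A_1v,v)\ge0$, we conclude that
\begin{equation}\label{traceA}
\int q(Ae_\omega,e_\omega)\,d\omega\ge\frac{mV}{(2\pi)^m|F'|}\int Q\,d\xi .
\end{equation}

\emph{Step 4. The deformation.} Define $R=(I-A/M)^{1/2}$ by the binomial series, which converges absolutely and has real coefficients. By \eqref{A}, $R$ preserves $\cS$ and is $q$-symmetric (compare the theory of symmetrizable operators \cite{Lax}). Hence
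\[
q(Rv)=q(v)-\frac{q(Av,v)}M\ge q(v)-\|v\|_*^2=-2\int_F|v|^2.
\]
Next, $\chi EE^*\chi=\frac1\pi\int_\R\chi e^{itH}\chi\,dt$, and $\|\chi e^{itH}\chi\|\le\min\{1,|F'|(4\pi|t|)^{-m/2}\}$. So $\int_{F'}|Ef|^2\le\frac2\pi T\|f\|^2$, and $K_R\ge-\frac4\pi T$. Lemma \ref{trace} and $q(e_\omega)\le0$ now give
\[
-\frac4\pi Tp\le\tr K_R\le-\frac1M\int q(Ae_\omega,e_\omega)\,d\omega .
\]
Together with \eqref{traceA}, this proves the proposition.
\end{proof}

\begin{lemma}\label{Phi}
For $0<s<1$ we have $\Phi(s)\ge\min\{1+\frac1{m-3},\,2.8\,\theta s\}$. For $s\ge1$ we have $\Phi(s)\ge1+\frac1{ms^2}$.
\end{lemma}
\begin{proof}
Let $\beta=1+\frac1{m-3}$. Apply the Hilbert transform to the identity $(1-t^2)w'+(m-3)tw=0$, using $\int w=1$, $\int w'=0$ and $\int tw'=-1$. The result is
\[
(1-s^2)\phi'(s)=(m-3)(\beta-\Phi(s)),\qquad0\le s<1.
\]
From $w(t)\le w(0)e^{-(m-3)t^2/2}$ we get $\phi(0)=\pi\theta w(0)\ge\theta\sqrt{\pi(m-3)/2}\ge2.8\,\theta$. The function $\phi$ increases until $\Phi$ first reaches $\beta$. Wherever $\Phi=\beta$ we have $\Phi'=\phi>0$, so $\Phi$ cannot return below $\beta$ in $(0,1)$. This proves the first claim. For $s\ge1$, the evenness of $w$ gives $\Phi(s)-1=\int\frac{t^2w(t)}{s^2-t^2}dt\ge\frac1{ms^2}$.
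\end{proof}

\subsection{Waves along a hypersurface}
Let $\Sigma\subset\R^m$ be a compact Lipschitz hypersurface with surface measure $\sigma$. Suppose that every ball of radius $r>0$ meets $\Sigma$ in measure at most $C_0r^{m-1}$. Given a unit vector $\nu$, call a Borel set $S\subset\Sigma$ \emph{$(\eps,\nu)$-flat} if
\[
|(z-z')\cdot\nu|\le\eps|z-z'|\qquad(z,z'\in S).
\]
Both $C_0$ and flatness are unaffected by dilations and translations.

\begin{lemma}\label{flat}
Let $0<\eps\le1/6$.

\noindent{\rm(a)} Suppose that, apart from a set of measure at most $\eps|\Sigma|$, the surface $\Sigma$ is a disjoint union of $(\eps,\nu_i)$-flat sets $S_i$, $1\le i\le I$. If $f_1,\dots,f_N$ are orthonormal in $L^2(S^{m-1})$ and $|b(\omega)|\le1$, then
\[
\sum_{l=1}^N\int_\Sigma|E(bf_l)|^2d\sigma\le C(\eps,C_0,m)\,IN+C(m)\,\eps|\Sigma|.
\]
{\rm(b)} Let $S$ be $(\eps,\nu)$-flat, and let $\hat\Psi$ be smooth and compactly supported in $\mathcal O_\nu=\{\xi:|\xi|<2,\ \xi\cdot\nu>3/2\}$. Then
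\[
\int_{S+x}|g*\Psi|\,d\sigma\le C(\Psi,C_0,m)\,\|K\|_1\qquad(x\in\R^m).
\]
This remains true if $\rho$ is replaced by $\chi$ in \eqref{Kform} and in the definition of $g$.
\end{lemma}
\begin{proof}
We first show that, for an $(\eps,\nu)$-flat set $S$,
\begin{equation}\label{transversal}
\int_S|Ef|^2d\sigma\le C(\eps,C_0,m)\|f\|^2\quad\text{if $f=0$ where }|\omega\cdot\nu|<3\eps.
\end{equation}
Take a smooth real $\psi$ on the sphere, equal to $1$ for $|\omega\cdot\nu|\ge3\eps$ and to $0$ for $|\omega\cdot\nu|\le2\eps$. The map $f\mapsto E(\psi f)|_S$, composed with its adjoint, has kernel $E(\psi^2)(z-z')$. The stationary points $\pm(z-z')/|z-z'|$ of this oscillatory integral lie at distance at least $\eps$ from the support of $\psi$. So the kernel is $O((1+|z-z'|)^{-m})$, and Schur's test gives \eqref{transversal}.

(a) For any Borel set $G\subset S^{m-1}$, Bessel's inequality gives the pointwise bound $\sum_l|E(1_Gbf_l)|^2\le\int_Gd\omega$. On the exceptional set use this with $G=S^{m-1}$. On $S_i$ use it with $G=\{|\omega\cdot\nu_i|<3\eps\}$, which has measure $O(\eps)$, and apply \eqref{transversal} to $(1-1_G)bf_l$.

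(b) We may take $\eps=1/6$. Let $G=\{|\omega\cdot\nu|\ge1/2\}$, $\psi_z=1_Ge^{-i\omega\cdot z}$ and $\kappa(z)=\langle K\psi_z,\psi_z\rangle$. If $\kappa_l$ and $f_l$ are the eigenvalues and orthonormal eigenfunctions of $K$, then $\kappa=\sum_l\kappa_l|E(1_Gf_l)|^2$. By \eqref{transversal}, $\int_{S+x}|\kappa|\,d\sigma\le C\|K\|_1$ for every $x$. On the other hand, by \eqref{Kkernel},
\[
\kappa(z)=-\int_G\int_G\hat g(\omega'-\omega)e^{i(\omega'-\omega)\cdot z}d\omega\,d\omega'.
\]
The image of $d\omega\,d\omega'$ under $(\omega,\omega')\mapsto\omega'-\omega$ has density $\mathcal J(\xi)=c(m)|\xi|^{-1}(4-|\xi|^2)^{(m-3)/2}$ on $\{|\xi|<2\}$. Moreover, $\omega'-\omega\in\mathcal O_\nu$ forces $\omega,\omega'\in G$. Hence $g*\Psi=\kappa*\Psi_1$, where $\hat\Psi_1=-(2\pi)^{-m}\hat\Psi/\mathcal J$. As $\Psi_1$ is integrable, the claim follows.
\end{proof}

\section{Proofs of the main results}
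\subsection{Proof of Theorem \ref{main2}}
Let $m\ge8$, and dilate $W$ so that $\lambda_n=1$. Put $\Lambda=25\,dV$. By Lemma \ref{volume}(c), $\Lambda\ge n\ge1$. The second assertion of the theorem will therefore follow from
\begin{equation}\label{master}
p\ge\frac{\Lambda^{1-7/m}}{600\,d^4}.
\end{equation}
If $N_D\le0.9\,V/d$, then $p\ge V/(10d)$ by Lemma \ref{volume}(a), and \eqref{master} holds. Otherwise Lemma \ref{volume}(c) gives $\eta\ge0.243/d$. In this case we apply Proposition \ref{layer} with
\[
\theta=1/\tau,\qquad\tau=\tfrac12\Lambda^{-1/m}\le\tfrac12.
\]

We estimate $Q$ by means of Lemma \ref{Phi}. For $s\ge\tau/2$ we have $\Phi>1$, so $Q\ge0$. Since $s^2\hat\chi=\hat g-(1-s^2)(\hat\chi-\hat\rho)$, the Cauchy--Schwarz inequality and the second line of \eqref{Q} yield
\[
Q\ge\frac{s^2|\hat\chi|^2}{2\big((\Phi-1)^{-1}+(1-s^2)^2\big)}\ge\frac{\tau^2}{2d}|\hat\chi|^2\qquad\text{for }\tau\le s\le1+\frac2m.
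\]
For $s<\tau/2$ we have $\Phi\ge2s/\tau$, and completing the square in the first line of \eqref{Q} gives
\[
Q\ge-\frac{s^2|\hat\rho|^2}{2\Phi}\ge-\frac{\tau^2}8|F'|^2.
\]
Now $|\hat\chi|\le|F'|$, and $(2\pi)^{-m}|F'|$ times the volume of $\{s\le\tau\}$ equals $V(2\tau)^m=0.04/d$. Hence
\[
\frac1{(2\pi)^m|F'|}\int Q\,d\xi\ge\frac{\tau^2}{2d}\cdot\frac{0.243-0.04}d-\frac{\tau^2}8\cdot\frac{0.04}{2^md}\ge\frac{\tau^2}{10\,d^2}.
\]

Stirling's formula gives
\begin{equation}\label{stirling}
\Gamma(m/2+1)\le2\sqrt m\,\Big(\frac m{2e}\Big)^{m/2}.
\end{equation}
Since $(\frac m{m-2})^{m/2}\le4$, it follows that
\[
T^{m/2}=3\Big(\frac m{m-2}\Big)^{m/2}\Gamma(m/2+1)\,V\le\Lambda\Big(\frac m{2e}\Big)^{m/2}.
\]
Thus $T\le T_*:=m/(21\tau^2)$. As $T_*/\tau\ge3$ and $\sqrt{1+\theta^2}\le1.12/\tau$, we also have $M\le6.2\,T_*/\tau$. Proposition \ref{layer} now gives
\[
p\ge\frac{441\pi}{248}\,\frac{V\tau^7}{m\,d^2}=\frac{441\pi}{248\cdot3200}\,\frac{\Lambda^{1-7/m}}{m\,d^3},
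\]
which implies \eqref{master}.

For the first assertion, Lemma \ref{volume}(b) and \eqref{stirling} show that
\begin{equation}\label{Lambda}
\Lambda\ge2\,(e/2)^m(2j/m)^m.
\end{equation}
By \cite{QW}, the first positive zero of $J_\nu$ exceeds $\nu+1.85\,\nu^{1/3}$ for $\nu>0$. Hence $(2j/m)^m\ge\exp(m^{1/3})$ for large $m$, and \eqref{master} gives $P_n\ge(e/2)^d$ once $d$ exceeds an absolute constant. In the remaining dimensions it suffices to know that $P_n\ge1$. This is proved in \cite{BKPS} for $d\ge3$, and in the next section for $d=2$.\qed

\subsection{Proof of Theorem \ref{main1}}
We again assume that $\lambda_n=1$.

\medskip\noindent{\bf Case (i), $d\ge70$.}
Here $m\ge69$, and the bound from \cite{QW} gives $j\ge m/2+4.9$. Since $(1+9.8/m)^m\ge(1+9.8/69)^{69}>e^{9.16}$, \eqref{Lambda} yields $\log\Lambda\ge9.8+0.306\,m$. By \eqref{master}, we have $p\ge d$ provided that
\[
(1-7/m)(9.8+0.306\,m)\ge\log600+5\log(m+1).
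\]
At $m=69$ the left side exceeds $27.7$ and the right side is less than $27.7$. For $m\ge69$ the derivative of the left side exceeds $0.3$, while that of the right side is at most $1/14$. This proves the claim.

\medskip\noindent{\bf Case (ii), $d=2$.}
Suppose that $p=0$. Then $q\ge0$ on $\cS$ by Lemma \ref{index}. The function $v=e^{y-ix}$ belongs to $\cS$, and $q(v)\le0$ by \eqref{john}. By the Cauchy--Schwarz inequality, $v$ is $q$-orthogonal to $\cS$. Now $\cS=(JH_0)^\perp$, and $JH_0$ is closed because $J$ is a Fredholm operator. Therefore $Jv=Ju$ for some $u\in H_0$. In particular, $u\in\cS$.

Let $\partial,\bar\partial$ be the Wirtinger derivatives in the variable $x+iy$, so that $\bar\partial v=0$. For $\psi\in C_0^\infty(\cH)$, integration by parts with the extension of $u$ gives
\[
4\int_W\partial u\,\bar\partial\psi=\int_W\nabla u\cdot\nabla\psi=\int_W\nabla v\cdot\nabla\psi=2\int_W\partial v\,\bar\partial\psi .
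\]
Put $G=2u-v$. We have shown that $\partial G$, extended by zero outside $W$, is weakly holomorphic in $\cH$. Its support is bounded, so it vanishes, and $G$ is antiholomorphic in $W$.

By \eqref{cone} and elliptic regularity, $G\in\cS$ is smooth up to $F$. The antiholomorphic function $\partial_yG-G$ vanishes on $F$, and hence in $W$. Thus $G=Ce^{y+ix}$ for a constant $C$. The condition $u|_B=0$ now reads $Ce^{2ix}=-1$ on $\partial W\cap\cH$, which confines this set to countably many vertical lines. This is impossible, since it meets the vertical ray below every point of $F$. Hence $p\ge1$.\qed

\subsection{Proof of Theorem \ref{main3}}
We apply section 3 to $kW$, where $k=\lambda_n$, and put $\Sigma=k\,\partial F'$. By Lemma \ref{volume}(c), $n\le C(m)|F'|k^m$. It is therefore enough to prove
\begin{equation}\label{goal}
p\ge c\,|\Sigma|=c\,k^{m-1}|\partial F'|.
\end{equation}
By \eqref{negpart}, this follows from the two estimates
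\begin{align}
\tr K_-&\le C_\eps\,p+C\eps|\Sigma|\qquad(0<\eps\le1/6),\label{upper}\\
\|K\|_1&\ge c\,|\Sigma|,\label{lower}
\end{align}
where $C$ and $c>0$ do not depend on $\eps$.

\medskip\noindent{\bf Part (i).}
Constants may depend on $F'$ and $c_0$, but not on $k$. We may assume that $k$ is large: bounded $k$ means bounded $n$, and $P_n\ge1$ by \cite{BKPS}.

Let $\nu(z)$ be the outer normal of $F'$. By the theorems of Rademacher and Egorov, for each $\eps$ there are finitely many disjoint sets $S_i\subset\partial F'$ and unit vectors $\nu_i$ with the following properties. Each $S_i$ is $(\eps,\nu_i)$-flat; on $S_i$ the tangent plane exists and $|\nu(z)-\nu_i|\le\eps$; and the rest of $\partial F'$ has measure at most $\eps|\partial F'|$.

Unit balls centered on $\Sigma$ meet it in measure bounded below. So \eqref{cone} gives
\[
1-\rho(x)\le e^{-2c_0\dist(x,\Sigma)}\le C\int_\Sigma e^{-2c_0|x-z|}d\sigma(z)\qquad(x\in kF').
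\]
Since $\int\rho\le\int\chi$, we deduce that
\begin{equation}\label{L1}
\|\chi-\rho\|_{L^1}\le2\int\chi(1-\rho)\le C|\Sigma|.
\end{equation}

To prove \eqref{upper}, let $v=Ef$ and $|\mathcal Dv|^2=|v|^2+|\nabla v|^2$. Discard the part of \eqref{Kform} outside $kF'$, which is nonnegative, and use Green's formula with $\Delta v=-v$:
\begin{equation}\label{green}
\begin{aligned}
-\langle Kf,f\rangle&\le-\frac12\operatorname{Re}\int_\Sigma\bar v\,\partial_\nu v\,d\sigma+\frac12\int\chi(1-\rho)|\mathcal Dv|^2dx\\
&\le\int_\Sigma|\mathcal Dv|^2d\sigma+C\int_{\R^m}e^{-2c_0|x|}\int_{\Sigma+x}|\mathcal Dv|^2d\sigma\,dx.
\end{aligned}
\end{equation}
Sum this over the orthonormal eigenfunctions of $K$ with negative eigenvalues, of which there are at most $p$. Translating or differentiating $Ef$ multiplies $f$ by a function of modulus at most $1$. Thus Lemma \ref{flat}(a) gives \eqref{upper}.

For \eqref{lower} we test at frequencies close to $2$, where $\rho$ contributes little to $g$. Fix a radial Schwartz function $\psi$ with $\hat\psi$ supported in the unit ball and $\int_{\R^{m-1}}\psi(x',0)\,dx'=1$. For $0<\delta<1/6$ put
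\[
\Psi_i(x)=\psi(\delta x)\exp\big(\sqrt{-1}\,(2-2\delta)\,x\cdot\nu_i\big).
\]
Then $\hat\Psi_i$ is compactly supported in $\mathcal O_{\nu_i}$, and
\[
g*\Psi_i=(\chi-\rho)*(1+\tfrac14\Delta)\Psi_i-\tfrac14\chi*\Delta\Psi_i .
\]
Direct differentiation shows that $|(1+\frac14\Delta)\Psi_i|\le C\delta(1+\delta|x|)^{-m}$. By \eqref{L1},
\[
\sum_i\int_{kS_i}\big|(\chi-\rho)*(1+\tfrac14\Delta)\Psi_i\big|\,d\sigma\le C_1\delta^{2-m}|\Sigma|,
\]
with $C_1$ independent of $\delta$, $\eps$ and $k$. Fix $\delta$ so that $C_1\delta\le1/16$.

For $z\in S_i$, the sets $k(F'-z)$ converge locally in measure to a half-space as $k\to\infty$. Therefore
\[
(\chi*\Delta\Psi_i)(kz)\longrightarrow\int_{x\cdot\nu(z)>0}\Delta\Psi_i\,dx .
\]
If $\nu(z)=\nu_i$, the limit has modulus $(2-2\delta)\delta^{1-m}$ by the divergence theorem. By continuity and rotation invariance, we can fix $\eps=\eps(\delta)\le1/6$ so that the modulus is at least $\delta^{1-m}$ whenever $|\nu(z)-\nu_i|\le\eps$. Fatou's lemma then gives
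\[
\sum_i\int_{kS_i}\tfrac14|\chi*\Delta\Psi_i|\,d\sigma\ge\tfrac18\delta^{1-m}|\Sigma|
\]
for large $k$. Hence $\sum_i\int_{kS_i}|g*\Psi_i|\,d\sigma\ge\frac1{16}\delta^{1-m}|\Sigma|$. The functions $\Psi_i$ and their number do not depend on $k$, so Lemma \ref{flat}(b) yields \eqref{lower}.

\medskip\noindent{\bf Part (ii).}
Now all constants depend only on $m$, and on $\eps$ where indicated. The standard John condition gives $\rho\le\chi$, so replacing $\rho$ by $\chi$ in \eqref{Kform} increases $K$. We make this replacement. The new operator still has at most $p$ negative eigenvalues, its trace is zero, and $g=-\frac14\Delta\chi$.

By convexity, $C_0$ depends only on $m$. Choose a finite $\eps$-net $\{\nu_i\}$ on the sphere, and partition the regular points of $\Sigma$ into sets $S_i$ on which $|\nu(z)-\nu_i|\le\eps$. These sets are $(\eps,\nu_i)$-flat, because $(z'-z)\cdot\nu(z)\le0\le(z'-z)\cdot\nu(z')$. The volume term in \eqref{green} is now absent, and \eqref{upper} follows as before.

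For \eqref{lower} take $\eps=1/6$. Choose $\hat\Psi_i\in C_0^\infty(\mathcal O_{\nu_i})$ that is nonzero at $\frac74\nu$ for all unit vectors $\nu$ with $|\nu-\nu_i|\le1/6$. Consider all pairs $(\nu,D)$, where $\nu$ is such a vector and $D\subset\{x\cdot\nu\le0\}$ is a closed convex set containing the ball of radius $1/4$ centered at $-\nu/4$. We claim that
\begin{equation}\label{compact}
\int|1_D*\Delta\Psi_i|\,e^{-|x|}dx\ge c>0 .
\end{equation}
By Blaschke's selection theorem, these pairs form a compact family for local convergence in measure. The integral is continuous on this family, so it suffices to show that it never vanishes. If it did, $\widehat{1_D}$ would vanish near $\frac74\nu$. Take a Schwartz function $\varphi$ on $\nu^\perp$, positive almost everywhere, whose Fourier transform is supported close to $0$. The bounded function $h(t)=\int1_D(x'+t\nu)\varphi(x')\,dx'$ is supported in $t\le0$, and $\hat h$ vanishes near $7/4$. As $\hat h$ is the boundary value of a function holomorphic in a half-plane, $h=0$. This is impossible, since $D$ contains a ball. Thus \eqref{compact} holds.

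Comparison with a cylinder \cite[sections 2.1 and 3.1]{BKPS} shows that the first Dirichlet eigenvalue of the Laplacian on $kF'$ is at most $1$. By Hardy's inequality for convex domains, this eigenvalue is at least $1/(4r^2)$, where $r$ is the inradius. So $r\ge1/2$. We use the following result of Sch\"utt and Werner \cite[Lemma 4]{SW}. If a convex body in $\R^m$ contains a ball of radius $r$ and $0<t<1$, then the boundary points lying on an inscribed ball of radius $tr$ carry at least the fraction $(1-t)^{m-1}$ of its surface measure.

Consequently, \eqref{compact} applies to $D=k\overline{F'}-z$ for a set of points $z\in\Sigma$ of measure at least $2^{1-m}|\Sigma|$. Integrating over this set and using Lemma \ref{flat}(b), we get
\[
c\,|\Sigma|\le\sum_i\int_{\R^m}e^{-|x|}\int_{S_i+x}|g*\Psi_i|\,d\sigma\,dx\le C\|K\|_1 .
\]
This is \eqref{lower}. Hence \eqref{goal} holds with $c$ depending only on $m$, and the proof is complete.\qed

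\end{document}
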